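# Iterated Logarithm Laws and Bahadur Representations for Quantiles in Dimension $d$: a measure transportation approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the real line, the asymptotic theory of a sample quantile requires only that the distribution function have a positive derivative at one point. We develop the corresponding theory for the unsmoothed empirical quantile and distribution functions obtained by transporting the Lebesgue-uniform distribution on a ball or a cube to a sample in $\mathbb R^d$. Our main result is a law of the iterated logarithm with its exact cluster set. The rate is $(\log n\,\log\log n/4\pi n)^{1/2}$ in the plane. For $d\ge3$ it is $\kappa_d(\log\log n/n)^{1/d}$, where $\kappa_d$ is the best constant in an inequality between displacement and entropy. The proof also yields an almost sure Bahadur representation in the plane, and limit distributions in every dimension. Apart from a moment of order larger than two, the only assumption is that the population quantile function has a nonsingular derivative at the point considered. For an absolutely continuous distribution this holds at almost every point, whatever its density and support.

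*MSC.* Primary 62G30, 60F15; secondary 49Q22, 35J96.

*Keywords.* Multivariate quantiles; law of the iterated logarithm; Bahadur representation; Monge–Ampère equation; Brunn–Minkowski inequality.

## 1. Introduction

Measure transportation provides $\mathbb R^d$ with distribution and quantile functions: they are the gradients of convex functions that map a distribution to a fixed reference distribution and back (Chernozhukov et al. 2017; Hallin et al. 2021). Hallin et al. prove a Glivenko–Cantelli theorem and close their paper by asking for Donsker theorems, iterated logarithm laws and Bahadur representations. These are the results that tell how far a sample quantile is from its target.

### 1.1 Sample quantiles on the real line

For $d=1$, a sample quantile is asymptotically a sample mean (Bahadur 1966). It is therefore asymptotically normal and obeys the law of the iterated logarithm. To first order, differentiability at the quantile itself is all that is needed (Ghosh 1971). Elsewhere, the distribution may have gaps, atoms or an unbounded density.

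It is not clear a priori that such a theory can exist for $d\ge2$. A quantile then depends on the whole distribution through a Monge–Ampère equation. Under a one-point assumption, that equation may be degenerate in every neighborhood of the point.

### 1.2 Empirical transport maps in $\mathbb R^d$, $d\ge 2$

The closest earlier results are of four types.

(a) *Consistency and rates.* Besides the two papers above, see Ghosal and Sen (2022) and Manole et al. (2024).

(b) *Smoothed or averaged errors.* Manole et al. (2023) prove pointwise central limit theorems for kernel-smoothed maps on the torus. González-Sanz, Mordant and Sheng (2026) prove a central limit theorem for potentials, and Kono (2026) for integral functionals. Both assume smooth data and $d\le3$.

(c) *Random matching.* For a uniform population, Ambrosio, Stra and Trevisan (2019) identify the mean squared displacement in the plane. Goldman, Huesmann and Otto (2021) linearize the map down to the microscopic scale, and Goldman and Huesmann (2022) obtain Gaussian limits for mesoscopic averages when $d=2,3$. Huesmann and Sturm (2013) construct an optimal transport from Lebesgue measure to a Poisson process.

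(d) *Influence functions.* For smooth densities on convex domains, González-Sanz, Sheng, Wu and Avella Medina (2026) show that the influence function of a quantile has a pole of order $d-1$. They conjecture a heavy-tailed limit for the sample quantile.

None of these results gives the almost sure fluctuations, or the limit distribution, of an unsmoothed sample quantile. We obtain both under the one-point assumption.

### 1.3 Outline of the paper

Section 2 states the limit theorems. Section 3 states the deterministic result behind them: the *difference* of two transport potentials is regular at a point where one of them is twice differentiable, however irregular each of them is nearby. Section 4 lists what remains open. Proofs are in Appendices A and B.

The main tool is the log-concavity of the volume of a Laguerre cell as a function of the potential, which takes the place of uniform ellipticity. Related convexity arguments underlie the global stability estimates of Letrouit and Manole (2026) and Ruan (2026). The iteration over scales follows the compactness method of Avellaneda and Lin (1987) and Savin (2007).

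### 1.4 Notation

Write $B_r$ for the open ball of radius $r$ centered at the origin, $|E|$ for Lebesgue measure, and $\operatorname{osc}_E g=\sup_Eg-\inf_Eg$. Without a subscript, $E=\mathbb R^d$. The symbol $\#$ denotes push-forward. Positive constants $c,C$ may change from line to line. Throughout, $d\ge2$.

## 2. Asymptotics of sample quantiles in $\mathbb R^d$

### 2.1 Distribution and quantile functions

Let $\Omega$ be an ellipsoid or a parallelepiped, and let $\mathrm U$ be the Lebesgue-uniform distribution on it. The unit ball is the choice of Boeckel et al. (2018). By McCann (1995), every distribution $\mu$ equals $\nabla\psi_\mu\#\mathrm U$ for a convex function $\psi_\mu$ on the interior of $\Omega$, unique up to a constant. Put
$$\phi_\mu(y)=\sup_{u\in\operatorname{int}\Omega}\{\langle u,y\rangle-\psi_\mu(u)\},\qquad y\in\mathbb R^d .$$
The quantile and distribution functions of $\mu$ are $\mathbf Q_\mu\in\partial\psi_\mu$ and $\mathbf F_\mu\in\partial\phi_\mu$. The results below hold for all measurable selections.

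Let $Z_1,Z_2,\dots$ be i.i.d. with distribution $P$ and empirical distributions $P_n$. Write $\mathbf Q_n=\mathbf Q_{P_n}$ and $\mathbf F_n=\mathbf F_{P_n}$.

**Assumption (A).** $P$ has a finite moment of some order $p>2$. The point $u_0$ is interior to $\Omega$, and for some $z_0$ and some symmetric positive definite matrix $A$,
$$\sup_{y\in\partial\psi_P(u)}|y-z_0-A(u-u_0)|=o(|u-u_0|)\qquad\text{as }u\to u_0 .$$

If $P$ is absolutely continuous, the differentiability condition holds at almost every $u_0$. This follows from Alexandrov's theorem and the Jacobian equation (McCann 1997).

Define the standardized errors by
$$S=\big(|\Omega|\sqrt{\det A}\big)^{-1/d}A^{-1/2},\qquad \mathbf V_n=S\big(\mathbf Q_n(u_0)-z_0\big),\qquad \mathbf W_n=SA\big(\mathbf F_n(z_0)-u_0\big).$$

### 2.2 The law of the iterated logarithm

Let $\mathcal M$ be the class of measures $\Lambda$ on $\mathbb R^d$ that, for some ball $B$, coincide with Lebesgue measure outside $B$ and satisfy $\Lambda(B)=|B|$.

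**Proposition 2.1.** *Let $d\ge3$ and $\Lambda\in\mathcal M$. Up to a constant, there is a unique convex $\Phi_\Lambda$ such that $\Phi_\Lambda-|\cdot|^2/2$ is bounded and $|\partial\Phi_\Lambda(E)|=\Lambda(E)$ for all Borel sets $E$.*

For a measure $\Lambda$ with density $\lambda$, put $H(\Lambda)=\int(\lambda\log\lambda-\lambda+1)$. Put $H(\Lambda)=\infty$ if there is no density. For $d\ge3$, let $\kappa_d$ be the smallest constant such that
$$\|\nabla\Phi_\Lambda-\mathrm{id}\|_\infty\le\kappa_d\,H(\Lambda)^{1/d}\qquad\text{for all }\Lambda\in\mathcal M. \tag{2.1}$$
Define
$$b_n=\Big(\frac{\log n\,\log\log n}{4\pi n}\Big)^{1/2}\quad(d=2),\qquad b_n=\kappa_d\Big(\frac{\log\log n}{n}\Big)^{1/d}\quad(d\ge3).$$

**Theorem 2.1 (Iterated logarithm).** *The constant $\kappa_d$ is positive and finite. Under Assumption (A), with probability one, each of the sequences $\mathbf V_n/b_n$ and $\mathbf W_n/b_n$ is bounded and has the closed unit ball as its set of limit points.*

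Thus $(\mathbf F_n(z_0)-u_0)/b_n$ clusters on an ellipsoid. Since $\det(SA)=1/|\Omega|$, the volume of that ellipsoid depends neither on $P$ nor on the point.

### 2.3 Bahadur representation and limit distributions

**Theorem 2.2 (The plane).** *Let $d=2$ and let Assumption (A) hold. Put $Y_i=S(Z_i-z_0)$ and*
$$X_{ni}=\frac{Y_i}{2\pi|Y_i|^2}\,\mathbf 1\{|Y_i|\ge n^{-1/2}\}.$$
*Both $\mathbf V_n$ and $-\mathbf W_n$ differ from $n^{-1}\sum_{i\le n}(X_{ni}-\mathrm EX_{ni})$ by remainders that are $o(b_n)$ almost surely and $o(\sqrt{\log n/n})$ in probability. In particular,*
$$\sqrt{8\pi n/\log n}\;\mathbf V_n\Rightarrow\mathcal N(0,I_2).$$

In higher dimension, the representation is local and nonlinear. Given a locally finite $\Lambda$ with $\Lambda(B_R)\le|B_{2R}|$, let $\Lambda^{[R]}\in\mathcal M$ equal $\Lambda$ on $B_R$, a constant multiple of Lebesgue measure on $B_{2R}\setminus B_R$, and Lebesgue measure elsewhere. All potentials are normalized to vanish at the origin.

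**Theorem 2.3 (Dimension $d\ge3$).** *Let $\Pi$ be a Poisson process of unit intensity on $\mathbb R^d$. As $k\to\infty$, $\Phi_{\Pi^{[2^k]}}$ converges locally uniformly, in probability, to a convex function $\Phi_\Pi$. Almost surely, $\Phi_\Pi$ is differentiable at $0$ and has a unique minimizer $\xi\neq0$. Under Assumption (A),*
$$n^{1/d}(\mathbf V_n,\mathbf W_n)\Rightarrow\big(\xi,\nabla\Phi_\Pi(0)\big).$$
*The limit is rotation invariant, and its norm exceeds $t$ with probability at most $Ce^{-ct^d}$.*

The limit of the sample quantile is therefore Gaussian for $d=2$ but not for $d\ge3$. Despite the pole of the influence function, it is never heavy-tailed.

## 3. Perturbations of a flat potential

In this section and in Appendix A, $\Omega$ is a convex body equipped with Lebesgue measure. The measures $\mu,\mu'$ are finitely supported and have mass $|\Omega|$. Write
$$\mathcal Y=\operatorname{spt}\mu,\qquad \nu=\mu'-\mu,\qquad\zeta=\phi_{\mu'}-\phi_\mu .$$
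Statements made at scale $1$ apply at scale $r$ after replacing $(\Omega,\mu,\phi_\mu)$ with $(\Omega/r,\ r^{-d}\mu(r\,\cdot),\ r^{-2}\phi_\mu(r\,\cdot))$.

**Definition 3.1.** Let
$$\epsilon_\mu(s)=s^{-2}\inf_{a\text{ affine}}\ \sup_{B_{100s}}\big|\phi_\mu-|\cdot|^2/2-a\big|.$$
Call $\mu$ *flat at scale $s$* if $\epsilon_\mu(s)\le\epsilon_0$.

The threshold $\epsilon_0>0$ depends only on $d$ and $p$. Each statement holds once $\epsilon_0$ is small enough, so a proof may use earlier statements with their larger thresholds.

Let $K(\mu)=\max\int\langle u,y\rangle\,d\pi$, the maximum being over couplings of Lebesgue measure on $\Omega$ with $\mu$. By duality, $K$ is concave with supergradient $\phi_\mu$. The *excess* of $\mu'$ over $\mu$ is
$$\mathcal E(\mu,\mu')=K(\mu)+\int\phi_\mu\,d\nu-K(\mu')=\min_\pi\int\big[\psi_\mu(u)+\phi_\mu(y)-\langle u,y\rangle\big]d\pi, \tag{3.1}$$
where $\pi$ now couples Lebesgue measure with $\mu'$. Set
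$$c_0=\frac1{2d+2},\qquad\beta=\frac{p-2}{10p},\qquad\gamma=\frac{\beta}{100d}.$$

**Proposition 3.1.** *If $\mu$ is flat at scale $1$ and $\mathcal E(\mu,\mu')\le\epsilon_0$, then $\operatorname{osc}_{B_2}\zeta\le C\mathcal E(\mu,\mu')^{c_0}$. If, moreover, $\nu=0$ outside $B_2$, the same bound holds for $\operatorname{osc}\zeta$.*

The next proposition covers two cases.

- *Local case:* $\mu$ is flat at scale $1$, and $\nu=0$ outside $B_1$.
- *Global case:* $\Omega$ is an ellipsoid or a parallelepiped, $\mu$ is flat at all scales in $[1,100]$, and the $p$th moments of $\mu,\mu'$ are at most $M$. Constants other than $\epsilon_0$ may then depend on $M$ and on the inner and outer radii of $\Omega$.

**Proposition 3.2.** *In either case, for $\eta>0$ small enough, there is a family $\mathcal H$ of at most $\eta^{-d-1}$ functions from $\mathcal Y$ to $[0,1]$, not depending on $\mu'$, with the following properties. Suppose that $\operatorname{spt}\mu'\subset\mathcal Y$ and*
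$$\Big|\int h\,d\nu\Big|\le\eta^{d/2}\Big(\int h\,d\mu+\eta^d\Big)^{1/2}\qquad\text{for all }h\in\mathcal H. \tag{3.2}$$

*(i) The oscillation of $\zeta$ is at most $\eta^{c_0}$, over $\mathbb R^d$ in the local case and over $B_{200}$ in the global case.*

*Suppose also that $\mu'$ is a constant multiple of $\mu$ on $B_{1/4}$, and that $\mu$ is flat at all scales in $[s_*,1]$, where $\eta^{3/2}\le s_*\le\eta^{10\gamma}$. Then:*

*(ii) $\epsilon_{\mu'}(s)\le\epsilon_\mu(s)+\eta^\gamma$ for all $s\ge s_*$ (with $s\le1$ in the global case).*

*(iii) We have*
$$\operatorname{osc}_{B_{s_*}}\big(\zeta-\langle e,\cdot\rangle\big)\le C\eta^{1+\gamma}s_* .$$
*Here $e=0$ if $d\ge3$. If $d=2$, then $e=\int G\,d\nu$, where $G:\mathcal Y\to\mathbb R^2$ does not depend on $\mu'$.*

*(iv) For $d=2$, $\int_{B_{1/2}}G\,d\mu=0$ and $|G|\le C$ outside $B_{1/2}$. Along any sequence for which $\eta\to0$ and $\epsilon_\mu(s)\to0$ for every $s>0$,*
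$$\sup_{y\in\mathcal Y\cap B_1\setminus B_{1/2}}\Big|G(y)+\frac y{2\pi|y|^2}\Big|\to0 .$$

In the applications, $\eta$ is roughly the ratio of the distance between observations to the current scale. The exponent $1+\gamma>1$ in (iii) makes the errors summable over scales.

## 4. Conclusions and perspectives

The first-order theory of sample quantiles extends to $\mathbb R^d$ under the univariate smoothness assumption, although the rates and limits change. In particular, the pointwise rates exclude a root-$n$ Donsker theorem in the uniform norm. Several questions are not settled here.

(i) The spherical uniform reference of Hallin et al. (2021) is not log-concave, and the proof of Lemma A.4 does not apply to it. Do the theorems hold for that reference?

(ii) Our empirical quantile function transports a continuous reference, as in Ghosal and Sen (2022). How do the limits change when that reference is replaced with an $n$-point grid?

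(iii) The moment assumption is needed only in the global case of Proposition 3.2. Can it be removed?

(iv) What is the value of $\kappa_d$?

## Appendix A. Proofs for Section 3

### A.1 Laguerre cells

The cell $C_y=\partial\phi_\mu(y)$ of $y\in\mathcal Y$ has volume $\mu_y=\mu(\{y\})$. Two points are *$\mu$-neighbors* if their cells share a facet. The neighbor graph is connected, and
$$C_y=\{u\in\Omega:\langle u,z-y\rangle\le\phi_\mu(z)-\phi_\mu(y)\text{ for all neighbors }z\text{ of }y\}.$$

For $g:\mathcal Y\to\mathbb R$, let $m_y(g)$ be the volume of the set of $u\in\Omega$ for which $y$ minimizes $\phi_\mu+g-\langle u,\cdot\rangle$ over $\mathcal Y$. The set attached to a convex combination of two functions contains the corresponding Minkowski combination of their sets. By the Brunn–Minkowski inequality, $\log m_y$ is concave. The derivative of $m$ at $0$ is a graph Laplacian $L$ (Kitagawa, Mérigot and Thibert 2019). We use only that $L$ is symmetric and annihilates constants.

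We also use the following standard consequences of convexity. Suppose $\epsilon_{\mu_n}(1)\to0$. After translating $\Omega_n$ and adding constants, $\phi_{\mu_n}\to|\cdot|^2/2$ on $B_{100}$. On compact subsets of $B_{100}$:

- $\partial\phi_{\mu_n}$ and $\partial\psi_{\mu_n}$ converge uniformly to the identity;
- $\mu_n$ converges to Lebesgue measure;
- cells are interior to $\Omega_n$, and neighbors are at distance $o(1)$.

In particular, each $x\in B_{99}$ is a convex combination $\sum\lambda_iy_i$ of support points within $o(1)$ of $x$, with $\phi_{\mu_n}(x)=\sum\lambda_i\phi_{\mu_n}(y_i)$. Hence $\zeta_n(x)\le\sum\lambda_i\zeta_n(y_i)$. If $\epsilon_{\mu'_n}(1)\to0$ too, there is a symmetric lower bound. We refer to this as *interpolation*: bounds on $\zeta_n$ minus an affine function extend from the supports to nearby points.

**Lemma A.1 (Maximum principle).** *If $\mu'_y=\mu_y>0$ and $\zeta(y)\ge\zeta(z)$ for all $\mu$-neighbors $z$ of $y$, then equality holds for all of them. The same is true of minima and $\mu'$-neighbors. If $\nu=0$ outside a set $E$ with $\mu(E)>0$, then $\operatorname{osc}\zeta=\operatorname{osc}_E\zeta$.*

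*Proof.* The inequalities give $\partial\phi_{\mu'}(y)\subset C_y$. If one of them is strict, a neighborhood of a facet is lost, contradicting $\mu'_y=\mu_y$.

Next, $\psi_{\mu'}\ge\psi_\mu-\max_{\mathcal Y}\zeta$, so $\zeta\le\max_{\mathcal Y}\zeta$ everywhere. By connectedness, this maximum is attained in $E$. For minima, exchange $\mu$ and $\mu'$. ∎

### A.2 Regularity of differences

**Lemma A.2.** *Let $\epsilon_{\mu_n}(1)\to0$ and $\epsilon_{\mu_n'}(1)\to0$, and let $D\subset B_{99}$ be open. Suppose that $\mu_n'=e^{t_nf_n}\mu_n$ on $D$, where $t_n>0$, $|f_n|\le1$ and $\|t_nf_n\|_\infty\to0$. Suppose that $g_n=(\zeta_n-a_n)/t_n$, with $a_n$ affine, satisfies $|g_n|\le1$ on $\mathcal Y_n\cap D$. Then, along a subsequence, $f_n\mu_n\to f\,dy$ vaguely, $g_n\to g$ locally uniformly in $D$, and $\Delta g=f$.*

*Proof.* If $t_n$ stays away from $0$, then $f_n\to0$ and $g_n$ is within $o(1)$ of an affine function, so the claim is clear. Assume that $t_n\to0$, that $f_n\mu_n\to f\,dy$, and that $\phi_{\mu_n}\to|\cdot|^2/2$.

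*Extrapolation.* Fix a ball $B$ with $\bar B\subset D$. Let $C_y(\tau)$ be the set of $u\in\mathbb R^d$ for which $y$ minimizes $\phi_{\mu_n}+\tau g_n-\langle u,\cdot\rangle$ over $\mathcal Y_n\cap\bar B$. For $y$ in a compact subset of $B$ and $n$ large, $C_y(0)$ is the $\mu_n$-cell of $y$, and $C_y(t_n)$ is a translate of its $\mu'_n$-cell. Since $\log|C_y(\tau)|$ is concave in $\tau$,
$$|C_y(\tau)|\le e^{\tau f_n(y)}\mu_{n,y}\qquad\text{for }\tau\notin(0,t_n). \tag{A.1}$$

*Differential inequalities.* Pass to a subsequence along which the graphs of $g_n$ over $\mathcal Y_n\cap\bar B$ converge in Hausdorff distance. Let $g_*\le g^*$ be the lower and upper boundaries of the limit. For fixed small $\tau>0$, put
$$g_\tau(u)=\min_{y\in\bar B}\Big\{g_*(y)+\frac{|y-u|^2}{2\tau}\Big\},\qquad\Psi_\tau=\frac{|\cdot|^2}2-\tau g_\tau .$$
The function $\Psi_\tau$ is convex, and $|\nabla\Psi_\tau-\mathrm{id}|\le2\sqrt\tau$ on $B$. The point $y_n(u)$ for which $u\in C_{y_n(u)}(\tau)$ converges to $\nabla\Psi_\tau(u)$ for almost every $u$.

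By (A.1), $\nabla\Psi_\tau$ pushes Lebesgue measure on a given compact subset of $B$ to a measure with density at most $1+\tau f+\tau^2$. The Jacobian equation (McCann 1997) and the inequality $x\ge1+\log x$ give, in the sense of distributions,
$$\Delta\Psi_\tau\ge d+\log\det D^2\Psi_\tau\ge d-\tau f(\nabla\Psi_\tau)-\tau^2 .$$
Thus $\Delta g_\tau\le f(\nabla\Psi_\tau)+\tau$.

As $\tau\downarrow0$, we have $g_\tau\uparrow g_*$ and $f(\nabla\Psi_\tau)\to f$ in $L^1_{\rm loc}$. It follows that $\Delta g_*\le f$. It also follows that $g_*(x)$ is at least the mean of $g_*$ over $x+B_s$, minus $s^2$, for every $x\in B$ and small $s$. Negative values of $\tau$ give the reverse inequalities for $g^*$.

*The two limits agree.* The definition of $y_n(u)$ gives $\limsup_n g_n(y_n(u))\le g_*(u)$. For $0\le\chi\in C_c(B)$, (A.1) yields
$$\int\big[\chi(1-g_n)\big](y_n(u))\,du\le e^\tau\int\chi(1-g_n)\,d\mu_n .$$
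Apply Fatou's lemma and let $\tau\to0$. This gives $\limsup\int\chi g_n\,d\mu_n\le\int\chi g_*$. Symmetrically, $\liminf\int\chi g_n\,d\mu_n\ge\int\chi g^*$.

Hence $g_*=g^*$ almost everywhere, and then everywhere by the mean value inequalities. Interpolation extends the convergence from $\mathcal Y_n$ to $B$. ∎

For a set $D$ and a multi-index $\alpha$, let $\chi_\alpha$ be equal on $D$ to $y^\alpha$ minus its $\mu$-mean over $D$, and zero elsewhere.

**Lemma A.3.** *Let $\mu,\mu'$ be flat at scale $1$, with $\mu'=e^f\mu$ on $D$ and $\|f\|_\infty\le\epsilon_0$.*

*(a) Let $(E,D)$ be $(B_{1/2},B_1)$ or $(B_2\setminus B_1,\ B_3\setminus\bar B_{1/2})$. For every $\theta>0$, with $\epsilon_0$, $C$ and $m$ depending on $\theta$,*
$$\operatorname{osc}_E\zeta\le\theta\operatorname{osc}_{\mathcal Y\cap D}\zeta+C\max_{|\alpha|\le m}\Big|\int\zeta\chi_\alpha\,d\mu\Big|+C\|f\|_\infty .$$

*(b) Let $D=B_1$, let $\mu$ be flat at all scales in $[s_*,1]$, and suppose $e_0:=\operatorname{osc}_{B_1}\zeta+\|f\|_\infty\le\epsilon_0\sqrt{s_*}$. There is an affine $a$ such that $|\nabla a|\le Ce_0$ and*
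$$\sup_{B_s}|\zeta-a|\le Ce_0s^{3/2}\qquad\text{for }s_*\le s\le1 .$$

*Proof.* (a) Take counterexamples with $\epsilon_0\to0$ and $C,m\to\infty$. Normalize by $t_n=\operatorname{osc}_{\mathcal Y_n\cap D}\zeta_n$, which is at least $\operatorname{osc}_E\zeta_n$ by interpolation. Lemma A.2 gives a bounded limit $g$ with $\operatorname{osc}_Eg\ge\theta$. But $g$ is uncorrelated on $D$ with every polynomial, hence constant.

(b) If $|g|\le1$ and $|\Delta g|\le1$ on $B_1$, then $g$ is within $C\theta^{7/4}$ of an affine function on $B_\theta$. Put $e(s)=s^{-3/2}\inf_a\sup_{B_s}|\zeta-a|$. By Lemma A.2 and scaling, there is a fixed $\theta\in(0,1)$ such that
$$e(\theta s)\le\tfrac12e(s)+\tfrac12\sqrt s\,\|f\|_\infty$$
whenever both measures are sufficiently flat at scale $s$.

Induction gives $e(s)\le Ce_0$ down to $s_*$. Indeed, the bounds already obtained imply $\epsilon_{\mu'}(s)\le C\epsilon_0+Ce_0s^{-1/2}\le C\epsilon_0$, so the induction can continue. Summing the differences between successive affine approximations gives $a$. ∎

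### A.3 Responses to bounded perturbations

Call $f$ *admissible* if $|f|\le1$, $f=0$ outside $B_{10}$, and $\int f\,d\mu=0$. Its *response* is
$$g_f^t=\big(\phi_{(1+tf)\mu}-\phi_\mu\big)/t .$$

**Lemma A.4.** *Let $\mu$ be flat at scale $1$, let $f,f'$ be admissible, and let $t,t'$ be nonzero and small. Then $\operatorname{osc}g_f^t\le C$, and*
$$\Big|\int g_f^tf'\,d\mu-\int g_{f'}^{t'}f\,d\mu\Big|\le C(|t|+|t'|), \tag{A.2}$$
$$K((1+tf)\mu)\ge K(\mu)+t\int\phi_\mu f\,d\mu-Ct^2, \tag{A.3}$$
$$K((1+tf)\mu)-K((1-tf)\mu)=2t\int\phi_\mu f\,d\mu+O(|t|^3). \tag{A.4}$$

*Proof.* Put $\zeta=tg_f^t$, and suppose first that $(1+tf)\mu$ is also flat. If $\operatorname{osc}\zeta\le C|t|$ failed for all choices of the constants, we could normalize by $\operatorname{osc}\zeta$ in Lemma A.2. By Lemma A.1, the limit would be a nonconstant harmonic function on $B_{20}$ attaining its maximum in $\bar B_{10}$. This is impossible. The bound so obtained keeps $(1+tf)\mu$ flat, so continuity in $t$ removes the extra assumption.

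Concavity of $\tau\mapsto\log m_y(\tau\zeta)$ on $[0,1]$ gives
$$(L\zeta)_y\ge\mu_y\log(1+tf(y))\ge\mu_y\big(tf(y)-t^2f(y)^2\big).$$
Both $L\zeta$ and $f\mu$ sum to zero. Hence
$$\|Lg_f^t-f\mu\|_{\ell^1}\le2|t|\int f^2d\mu\le C|t| .$$
The symmetry of $L$ and the oscillation bound now give (A.2).

Finally,
$$K((1+tf)\mu)-K(\mu)=t\int\phi_\mu f\,d\mu+\int_0^t\tau\int g_f^\tau f\,d\mu\,d\tau .$$
This gives (A.3). Combined with (A.2) for $f'=f$, it gives (A.4). ∎

### A.4 Proof of Proposition 3.1

Write $\mathcal E=\mathcal E(\mu,\mu')$, and translate $\Omega$ so that $\phi_\mu$ is close to $|\cdot|^2/2$. The minimum in (3.1) is attained at $y=\nabla\psi_{\mu'}(u)$. As $\epsilon_0\to0$, this forces $\nabla\psi_{\mu'}\to\mathrm{id}$ in measure on $B_{99}$, hence locally uniformly. So $\mu'$ is flat at scale $1/2$.

Let $f$ be admissible for $\mu'$ at that scale. By duality,
$$K((1+tf)\mu')\le K(\mu')+\mathcal E+t\int\phi_\mu f\,d\mu' .$$
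Together with (A.3) for $\mu'$, this gives $t\int\zeta f\,d\mu'\le\mathcal E+Ct^2$. Take $t=\sqrt{\mathcal E}$ and optimize over $f$. For some constant $b$,
$$\int_{B_5}|\zeta-b|\,d\mu'\le C\sqrt{\mathcal E}.$$

The function $\psi_\mu-\psi_{\mu'}-\zeta(\nabla\psi_{\mu'})$ is nonnegative with integral $\mathcal E$. Therefore $\int_{B_4}|\psi_\mu-\psi_{\mu'}-b|\le C\sqrt{\mathcal E}$. The integrand is $C$-Lipschitz, so it is at most $C\mathcal E^{c_0}$ on $B_3$. Taking conjugates gives the bound for $\zeta$ on $B_2$. Lemma A.1 gives the last assertion. ∎

### A.5 Proof of Proposition 3.2

Put $t=\eta^{1/2+\beta}$. We use a list of $O(\log(1/\eta))$ admissible functions $f$ supported in $B_{1/4}$. It consists of $f=0$ and, for (ii)–(iv), the functions specified in Steps 3 and 4. The family $\mathcal H$ consists of $\mathbf 1_{B_{1/4}}$ and the functions attached to this list in Steps 1 and 2. None of them depends on $\mu'$.

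Under the hypotheses of (ii), (3.2) shows that $\mu'=(1+O(\eta^{d/2}))\mu$ on $B_{1/4}$.

*Step 1: the excess.* We claim that, for $f$ in the list,
$$\mathcal E(\mu\pm tf\mu,\ \mu'\pm tf\mu)\le\eta^{3/2+3\beta}. \tag{A.5}$$
Let $\psi$ and $C_y$ be the potential and the cells of $\tilde\mu=\mu\pm tf\mu$, which is flat by Lemma A.4. Let $\lambda$ have density $1+\nu_y/\tilde\mu_y$ on $C_y$. Then $\nabla\psi\#\lambda=\tilde\mu+\nu$.

In the local case, $\lambda$ is Lebesgue measure outside a ball $\Omega'$ of radius $2$. In the global case, put $\Omega'=\Omega$. There is a bi-Lipschitz volume-preserving map from $\Omega'$ to a cube (for the ball, see Griepentrog et al. 2008). We identify $\Omega'$ with that cube and bisect it cyclically along the coordinates, as long as the boxes have volume at least $16\eta^d$.

For each box $R$, include $h_R(y)=|C_y\cap R|/|C_y|$ in $\mathcal H$. We have $\int h_R\,d\nu=\lambda(R)-|R|$ and $\int h_R\,d\mu\le2|R|$. So (3.2) gives
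$$\big|\lambda(R)/|R|-1\big|\le2\big(\eta^d/|R|\big)^{1/2}\le\tfrac12 .$$
As in Ajtai, Komlós and Tusnády (1984), consecutive histograms of $\lambda$ are mapped to each other by a piecewise affine change of the bisected coordinate. In boxes of diameter $\ell$, points move by at most $C\ell(\eta/\ell)^{d/2}$. Summing over levels gives a coupling $\pi$ of Lebesgue measure and $\lambda$ under which
$$|u-v|\le\delta:=C\eta\log(1/\eta).$$

Use $(u,\nabla\psi(v))$ in (3.1). The excess is at most $\delta\int|\nabla\psi(u)-\nabla\psi(v)|\,d\pi$. For a convex function,
$$\operatorname{diam}\partial\psi(u+\bar B_\delta)\le C\delta^{1-d}\,\Delta\psi(u+B_{3\delta}).$$
This follows from the interior $L^1$–$L^\infty$ gradient bound and Poincaré's inequality in BV, as in Carlier, Delalande and Mérigot (2025). In the local case, integration gives the bound $C\delta^2$.

In the global case, let $T$ be the set of points within $5\delta$ of $\partial\Omega$. By Hölder's inequality and the moment bounds, the pairs with $u\in T$ contribute at most $C\delta\,|T|^{1-1/p}\le C\delta^{2-1/p}$. The other pairs contribute at most
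$$C\delta^2\,\Delta\psi\big(\{\operatorname{dist}(\cdot,\partial\Omega)\ge2\delta\}\big)\le C\delta\int_T|\nabla\psi|\le C\delta^{2-1/p}.$$
Since $2-1/p=3/2+5\beta$, (A.5) follows. Proposition 3.1, applied at scale $100$ in the global case, gives (i).

*Step 2: linear functionals.* By (i), $\mu'$ is flat at scale $1$. By (3.1) and (A.5),
$$K(\mu'\pm tf\mu)=K(\mu\pm tf\mu)+\int\phi_{\mu\pm tf\mu}\,d\nu+O(\eta^{3/2+3\beta}).$$
Subtract these two identities, apply (A.4) to both $\mu$ and $\mu'$, and divide by $2t$. With $\bar g_f=(g_f^t+g_f^{-t})/2$, we obtain
$$\int\zeta f\,d\mu=\int\bar g_f\,d\nu+O(\eta^{1+2\beta}). \tag{A.6}$$
Include $\bar g_f$ in $\mathcal H$, rescaled to take values in $[0,1]$ and, in the local case, set to zero outside $B_1$. Then $|\int\bar g_f\,d\nu|\le C\eta^{d/2}$. Thus
$$\Big|\int\zeta f\,d\mu\Big|\le C\omega,\qquad\omega:=\begin{cases}\eta,&d=2,\\ \eta^{1+2\beta},&d\ge3.\end{cases}$$

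*Step 3: pointwise bounds.* Since $c_0>30\gamma$, (i) already gives (ii) for $s\ge\eta^\gamma/1000$. Apply Lemma A.3(a) for balls, with $\theta=2^{-2/\gamma}$, at the dyadic scales $s\in[\eta^\gamma,1/4]$. The list contains the corresponding rescaled functions $\chi_\alpha/2$. We obtain
$$\operatorname{osc}_{B_{s/2}}\zeta\le\theta\operatorname{osc}_{B_s}\zeta+C\eta^{-d\gamma}\omega .$$
By iteration, $\operatorname{osc}_{B_{s_1}}\zeta\le C\eta^{-d\gamma}\omega$ for some $s_1\in[\eta^\gamma/2,\eta^\gamma]$.

Put $e_1=\eta^{-(d+2)\gamma}\omega$. Then $e_1\le\eta^{0.9}$, while $\sqrt{s_*}\ge\eta^{0.75}$. So Lemma A.3(b) applies at scale $s_1$. It gives an affine $a$ with
$$|\nabla a|\le Ce_1,\qquad\sup_{B_s}|\zeta-a|\le Ce_1s^{3/2}\quad(s_*\le s\le s_1). \tag{A.7}$$
This proves the rest of (ii). For $d\ge3$ we have $e_1\le\eta^{1+\beta}$, so it also proves (iii).

*Step 4: the slope in the plane.* Let $d=2$ and $s_2=\eta^{10\gamma}$. Let $\ell_s(g)$ be the slope of the least squares affine fit to $g$ in $L^2(\mu|_{B_s})$. We argue one coordinate at a time.

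By flatness, $\ell_{s_2}(g)=N\int gf_0\,d\mu$, where $N=Cs_2^{-3}$ and $f_0$ is admissible and supported in $B_{s_2}$. Add $f_0$ to the list. Put $G^\pm=Ng_{f_0}^{\pm t}$, normalized to have $\mu$-mean zero on $B_{1/2}$, and $G=(G^++G^-)/2$. By (A.7) and (A.6),
$$\nabla a=\ell_{s_2}(\zeta)+O(\eta^{1-4\gamma+5\gamma})=\int G\,d\nu+O(\eta^{1+\gamma}).$$
Together with (A.7) at $s=s_*$, this proves (iii).

*Step 5: the kernel.* Let $s_2\le s\le1$, and let $f$ be admissible at scale $s$. By (A.2), with $t'$ arbitrarily small,
$$\int G^\pm f\,d\mu=\ell_{s_2}(g_f^{t'})+O(Nt),\qquad Nt\le s_2 . \tag{A.8}$$
Lemmas A.4 and A.3(b), at scale $s$, give $|\ell_{s_2}(g_f^{t'})|\le Cs$. Hence $|\int G^\pm f\,d\mu|\le Cs$.

Let $w(s)=\operatorname{osc}_{\mathcal Y\setminus B_s}G^\pm$. Lemma A.4 at scale $s_2$ gives $w\le C/s_2$, and shows that $(1\pm tf_0)\mu$ is flat at all scales in $[s_2,1]$. Neighbors of points of $B_s$ lie in $B_{2s}$. For $s\ge2s_2$, Lemma A.1 therefore shows that the extreme values defining $w(s)$ are attained in $B_{2s}\setminus B_s$. Lemma A.3(a) for annuli gives
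$$w(s)\le\tfrac14w(s/2)+C/s .$$
Thus $w(s)\le C/s$. Testing with a combination of the indicators of $B_{1/2}$ and $B_1$ gives $|G^\pm|\le C$ outside $B_{1/4}$.

Now take a sequence as in (iv). By Lemma A.2, $G^\pm$ converges uniformly on $B_1\setminus B_{1/2}$ along subsequences. To identify the limit, take $f=h-b\mathbf 1_{B_{1/2}}$, where $h$ is continuous and supported in that annulus, and $b$ makes $\int f\,d\mu=0$.

As $t'\to0$ along the sequence, Lemmas A.4 and A.2 show that $g_f^{t'}$ converges locally uniformly on $\mathbb R^2$, modulo constants and along a subsequence. The limit $g$ is bounded and solves $\Delta g=f$. By Liouville's theorem, it is the logarithmic potential of $f$ plus a constant.

Lemma A.3(b) gives $|\ell_{s_2}(g_f^{t'})-\ell_s(g_f^{t'})|\le C\sqrt s$. Passing to the limit in (A.8), and then letting $s\to0$, we find
$$\int G^\pm h\,d\mu\to\nabla g(0)=-\int\frac{y}{2\pi|y|^2}\,h(y)\,dy .$$
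This proves (iv). ∎

## Appendix B. Proofs for Section 2

The changes of variables $y\mapsto S(y-z_0)$ and $u\mapsto SA(u-u_0)$ preserve gradients of convex functions. We may therefore assume $u_0=z_0=0$, $A=I$ and $|\Omega|=1$. Then
$$\phi_P(y)=|y|^2/2+o(|y|^2).$$
As $s\to0$, $\epsilon_P(s)\to0$ and $s^{-d}P(s\,\cdot)$ converges vaguely to Lebesgue measure. Fix $\bar r$ with $\epsilon_P\le\epsilon_0/2$ on $(0,100\bar r]$. Write $M_p(\mu)=\int|y|^pd\mu$, and fix $M>M_p(P)$.

Convexity gives the following implication, for $\epsilon_\mu(s)\le\epsilon_0$:
$$|\mathbf F_\mu(0)|\le s\quad\Longrightarrow\quad|\mathbf Q_\mu(0)+\mathbf F_\mu(0)|\le C\sqrt{\epsilon_\mu(s)}\;s . \tag{B.1}$$

Section 3 concerns finitely supported measures, but its constants do not depend on the support. To apply it for a fixed sample size, round all points by finite-valued maps that converge pointwise to the identity, do not increase norms, and preserve the finitely many balls used. The potentials $\phi$ converge locally uniformly, and the estimates pass to the limit. We use this reduction without further comment.

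### B.1 Inserting the sample from the center outward

Let $x\ge1$, and put
$$\rho=(x/n)^{1/d},\qquad r_k=2^k\rho,\qquad N_k=nr_k^d .$$
Let $k^*$ be the last index with $r_k\le\bar r$. For $n\le m\le2n$, let $w_k$ be $1/m$ rounded up to a multiple of $1/(nN_k)$. Define the probability measure $\mu_k^m$ to be

- $w_k\sum_{i\le m}\delta_{Z_i}$ on $B_{r_{k-1}}$,
- a constant multiple of $P$ on $B_{r_k}\setminus B_{r_{k-1}}$,
- $P$ elsewhere.

**Lemma B.1.** *Let $k_0<k^*$ exceed a constant depending on $P$ and $M$. With probability at least $1-e^{-k_0x}$, the following hold for all $m\in[n,2n]$ with $M_p(P_m)\le M$.*

*(a) $\epsilon_{P_m}(s)\le\epsilon_P(s)+2^{-ck_0}$ for $r_{k_0}\le s\le\bar r/2$.*

*(b) If $d\ge3$ and $k_0\le k\le k^*$, the oscillation of $\phi_{P_m}-\phi_{\mu_k^m}$ on the ball of radius $2^{k_0/2}\rho$ is at most $C_{k_0}2^{-ck}\rho^2$.*

*(c) If $d\ge3$ and $\rho$ is small enough, $|\mathbf F_m(0)|+|\mathbf Q_m(0)|\le C_{k_0}\rho$.*

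*Proof.* By the maximal form of Bernstein's inequality,
$$\max_{m\le2n}\big|m(P_m-P)(B_{r_k})\big|\le Ck\sqrt{xN_k}\qquad(k_0-1\le k<k^*), \tag{B.2}$$
except with probability $\sum_k2e^{-xk^2}$. On this event the $\mu_k^m$ are well defined.

Consider the chain $P,\mu_{k_0}^m,\dots,\mu_{k^*}^m,P_m$. The step leading to $\mu_k^m$ is local at scale $r_k$. The last step is global at scale $r_{k^*}$. At scale $r_k$ we use
$$\eta_k=C_1k^{2/d}2^{-k},\qquad s_*=r_*/r_k,\qquad\text{where } r_*=\eta_{k_0}^{10\gamma}r_{k_0}.$$
These satisfy $\eta_k^{3/2}\le s_*\le\eta_k^{10\gamma}$ and $2^{k_0/2}\rho\le r_*\le r_{k_0}$.

Each step inserts the observations lying in a set $E$, which is a ball, an annulus, or the complement of a ball. Condition on which observations fall in $E$, and on the positions of all the others. This determines the event (B.2) and the starting measure $\mu$, hence also $\mathcal H$.

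The conditional mean of $\nu$ has density $O(k\sqrt{x/N_k})$ with respect to $\mu$. After rescaling, the centered part of $\int h\,d\nu$ is a sum of independent terms bounded by $C/N_k$, with total variance at most $C\int h\,d\mu/N_k$. For $C_1$ large, Bernstein's inequality shows that (3.2) fails for a given $h$ with conditional probability at most $2e^{-xk^2}$.

As $m$ ranges over $[n,2n]$, the step at scale $r_k$ involves at most $CN_k$ distinct pairs of measures. Indeed, the rounded weights and the number of observations used are monotone in $m$, and each takes at most $CN_k$ values. So the total failure probability is at most
$$\sum_{k\ge k_0-1}CN_k\eta_k^{-d-1}e^{-xk^2}\le e^{-k_0x}.$$

Apply Proposition 3.2(i) to the first step, and (ii) to the others. At scales $s\ge r_*$, $\epsilon_\mu(s)$ increases in total by at most $2\sum_{k\ge k_0}\eta_k^\gamma\le2^{-ck_0}$. This justifies the successive applications and proves (a).

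For $d\ge3$, by (iii), each step after the first changes the potential on $B_{r_*}$ by an oscillation of at most
$$C\eta_k^{1+\gamma}r_kr_*\le C2^{-\gamma k/2}\rho\,r_* .$$
Summation gives (b). Including the first step gives $\operatorname{osc}_{B_{r_*}}\phi_{P_m}\le C_{k_0}\rho^2$. This bounds $\mathbf F_m(0)$, and (B.1) completes (c). ∎

### B.2 Proofs of Theorem 2.2 and of Theorem 2.1 for $d=2$

In this subsection the radii decrease. Put
$$r_k=2^{-k}\bar r/200,\qquad N_k=nr_k^2,\qquad r_*=(\log n)^{1/8}n^{-1/2}.$$
Let $J$ be the last index with $N_J\ge\sqrt{\log n}$. Define
$$\Gamma_n(y)=\frac y{2\pi|y|^2}\mathbf 1\{|y|\ge r_J\},\qquad T_n(\mu)=\mathbf F_\mu(0)+\int\Gamma_n\,d\mu .$$
We select $\mathbf F_\mu(0)$ of minimal norm. For measures flat at scale $r_J$, other selections differ by $O(r_J)$, which is negligible.

**Lemma B.2.** *Let $P^{(n)}$ be distributions with $M_p(P^{(n)})\le M$ and $\epsilon_{P^{(n)}}\le\epsilon_P+o(1)$ uniformly on $[r_*,\bar r/2]$. Let $\hat P$ be the empirical distribution of $n$ draws from $P^{(n)}$. The draws may be independent or, if $P^{(n)}$ is an empirical distribution of at least $n$ points, made without replacement. Then $R=T_n(\hat P)-T_n(P^{(n)})$ is $o(\sqrt{\log n/n})$ in probability. Moreover, for all $\delta,M'>0$,*
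$$\Pr\big(|R|>\delta b_n,\ M_p(\hat P)\le M'\big)=O\big((\log n)^{-2}\big).$$

*Proof.* Put $\mu_0=P^{(n)}$. For $1\le k\le J$, let $\mu_k$ equal $\hat P$ outside $B_{r_k}$ and a constant multiple of $P^{(n)}$ inside. Thus $\mu_k$ is the conditional mean of $\hat P$ given the draws outside $B_{r_k}$.

Consider the chain $\mu_0,\dots,\mu_J,\hat P$, and treat the step starting from $\mu_k$ at scale $r_k$. The first step is global and the others are local. Take $\eta_k=N_k^{-1/2+\gamma/4}$ and $s_*=r_*/r_k$, which lies in $[N_k^{-1/2},N_k^{-1/4}]$.

The inequalities of Bernstein and Hoeffding remain valid without replacement (Hoeffding 1963, Theorem 4). So (3.2) fails at step $k$ with conditional probability at most $2\eta_k^{-3}\exp(-cN_k^{\gamma/2})$. These probabilities sum to $O((\log n)^{-2})$. Until the first failure of (3.2) or of the moment bound, Proposition 3.2(ii) gives $\epsilon_{\mu_k}\le\epsilon_P+o(1)$ on $[r_*,r_0]$.

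Let $G_k=r_k^{-1}G(\cdot/r_k)$ be the kernel of step $k$, and $\nu_k=\mu_{k+1}-\mu_k$. We have $\sum_{k<J} r_k\eta_k^{1+\gamma}=o(n^{-1/2})$. If nothing fails, summing (iii) and applying (i) to the last step gives
$$R=\sum_{k<J}D_k+O(r_J),\qquad D_k=\int(G_k+\Gamma_n)\,d\nu_k .$$
Set $D_k=0$ after a failure. The $D_k$ are martingale differences.

Given the past, $nD_k$ is a centered sum of at most $CN_k$ evaluations of one function. That function is $G_k+\Gamma_n$, with its values on $B_{r_{k+1}}$ replaced by their mean. It is bounded by $\theta_{k,n}/r_k$, where the $\theta_{k,n}$ are deterministic, bounded, and tend to $0$ as $k,n\to\infty$. This follows from (iv), together with the fact that, by flatness and symmetry, $\Gamma_n$ has integral $o(r_j)$ on $B_{r_j}\setminus B_{r_{j+1}}$.

By Hoeffding's bound, each coordinate of $\sum D_k$ is sub-Gaussian with variance parameter
$$Cn^{-1}\sum_{k<J}\theta_{k,n}^2=o(\log n/n).$$
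This proves the probability bound. The convergence in probability follows as well, since $M_p(\hat P)$ is bounded in probability. ∎

*The representation.* With $P^{(n)}=P$, Lemma B.2 gives
$$\mathbf F_n(0)=-\int\Gamma_n\,d(P_n-P)+o_{\Pr}\big(\sqrt{\log n/n}\big).$$

For the almost sure version, let $n=2^j$. Apply Lemma B.1(a) with $x=\log\log n$ and $k_0=\lfloor\log\log\log n\rfloor$, together with the strong law for $M_p(P_m)$. Almost surely, for large $j$, every $P_m$ with $m\in[n,2n]$ satisfies the hypotheses on $P^{(n)}$ in Lemma B.2, with a deterministic $o(1)$. Call such an $m$ *good*.

Let $\tau$ be the largest good $m\in[n,2n]$ with $|T_n(P_m)-T_n(P)|>2\delta b_n$, if there is one. The event $\{\tau=m\}$ is determined by $P_m,Z_{m+1},Z_{m+2},\dots$. Given these, $P_n$ is the empirical distribution of a sample without replacement from $P_m$.

Lemma B.2 holds for every sequence $P^{(n)}$, hence uniformly over good $P_m$. Together with Markov's inequality, it shows that, for large $n$, with conditional probability at least $1/2$,
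$$|T_n(P_n)-T_n(P_m)|\le\delta b_n\quad\text{and}\quad M_p(P_n)\le4M .$$
Therefore
$$\Pr(\tau\text{ exists})\le2\Pr\big(|T_n(P_n)-T_n(P)|>\delta b_n,\ M_p(P_n)\le4M\big)=O(j^{-2}).$$
By the Borel–Cantelli lemma, almost surely and uniformly in $m\in[n,2n]$,
$$\mathbf F_m(0)=-\int\Gamma_n\,d(P_m-P)+o(b_m).$$

*The truncation level.* Replace the level $r_J$ for the $i$th observation by $m^{-1/2}$ or by $i^{-1/2}$. The centered sum changes by at most $\Sigma+\mathrm E\Sigma$, where
$$\Sigma=\sum_{i\le2n}\min\big(\sqrt{2n},|Z_i|^{-1}\big)\mathbf 1\{|Z_i|\le r_J\vee i^{-1/2}\}.$$
We have $\mathrm E\Sigma\le Cnr_J$. By Bernstein's inequality, $\Sigma\le C'nr_J$ except with probability $\exp(-c(\log n)^{1/4})$, which is summable along $n=2^j$. The change is negligible in both senses.

*The linear term.* Let $X_i=Z_i(2\pi|Z_i|^2)^{-1}\mathbf 1\{|Z_i|\ge i^{-1/2}\}$. These vectors are independent, have bounded means, and satisfy $|X_i|\le\sqrt i$. Summation over dyadic annuli gives
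$$\operatorname{Cov}(X_i)=\frac{\log i}{8\pi}\big(I_2+o(1)\big).$$
Lindeberg's theorem gives the normal limit. Kolmogorov's law of the iterated logarithm gives, for each unit vector $v$,
$$\limsup_n\frac1{nb_n}\sum_{i\le n}\langle v,X_i-\mathrm EX_i\rangle=1\quad\text{a.s.}$$

Following Finkelstein (1971), append to $X_i$ an independent third coordinate $\pm\sqrt{\log i/8\pi}$ with a fair random sign. The same limit holds in a countable dense set of directions of $\mathbb R^3$. So the cluster set in $\mathbb R^3$ lies in the unit ball and contains the unit sphere. Its projection is the unit disc.

This proves all the assertions on $\mathbf W_n=\mathbf F_n(0)$. By (B.1) and Lemma B.1(a), almost surely,
$$|\mathbf V_n+\mathbf W_n|=o\big(|\mathbf W_n|+r_*\big).$$
The assertions on $\mathbf V_n$ follow. ∎

### B.3 Proof of Proposition 2.1

From now on, $d\ge3$. Caffarelli and Li (2003) prove that a convex solution of $\det D^2\Phi=1$ outside a bounded set differs from a quadratic polynomial by $O(|y|^{2-d})$ at infinity. Hence the difference of two solutions in Proposition 2.1 has a limit at infinity. The comparison principle for Monge–Ampère measures (Figalli 2017), applied on large balls, shows that this difference is constant. This proves uniqueness.

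Existence follows from the next lemma, applied with $P=\mathrm U$.

**Lemma B.3.** *Let $\rho_j\to0$, and let $\mu_j$ be distributions equal to $P$ outside $B_{R\rho_j}$. If $\rho_j^{-d}\mu_j(\rho_j\cdot)\to\Lambda$ vaguely, then $\rho_j^{-2}\phi_{\mu_j}(\rho_j\cdot)\to\Phi_\Lambda$ locally uniformly.*

*Proof.* In (3.1), keep the population coupling outside $B_{R\rho_j}$ and couple the remaining mass arbitrarily. This gives $\mathcal E(P,\mu_j)\le C(R\rho_j)^{d+2}$. Apply Proposition 3.1 at scale $C'R\rho_j$, with $C'$ a large constant. We obtain
$$\operatorname{osc}(\phi_{\mu_j}-\phi_P)\le CR^2\rho_j^2 .$$
The rescaled potentials are therefore precompact. Every limit has Monge–Ampère measure $\Lambda$ and differs from $|\cdot|^2/2$ by a bounded function. Uniqueness concludes the proof. ∎

### B.4 Proof of Theorem 2.1 for $d\ge3$

Put
$$a_m=\log\log m,\qquad\rho_m=(a_m/m)^{1/d},\qquad\Lambda_m=\rho_m^{-d}P_m(\rho_m\cdot),\qquad\Phi_m=\rho_m^{-2}\phi_{P_m}(\rho_m\cdot).$$

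*Step 1: limit points of $\Lambda_m$.* We need two facts of the type proved by Deheuvels and Mason (1990).

- Almost surely, $(\Lambda_m)$ is vaguely precompact, and its limit points satisfy $H\le1$.
- Any given $\Lambda\in\mathcal M$ with $H(\Lambda)<1$ is almost surely a limit point.

Write $Z_i=\nabla\psi_P(U_i)$ with $U_i$ i.i.d. uniform on $\Omega$. By Assumption (A), it suffices to prove both facts for the $U_i$.

Let $f\in C_c(\mathbb R^d)$ and $n=2^j$. By the maximal inequality for exponential supermartingales,
$$\sum_{i\le m}f(U_i/\rho_n)\le(1+\delta)a_n+m\rho_n^d\int(e^f-1)\qquad\text{for all }m,$$
except with probability $e^{-(1+\delta)a_n}$. This is summable in $j$. Use a countable dense family of functions $f$, and take $m\in[n,2n]$. We obtain precompactness. After passing to a subsequence along which $\rho_m/\rho_n$ converges, we also find that every limit point satisfies
$$\int f\,d\Lambda-\int(e^f-1)\le1\qquad\text{for all }f\in C_c(\mathbb R^d).$$
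The supremum of the left side is $H(\Lambda)$. This proves the first fact.

For the second, take $n_j=\lceil\exp(j^{1+\delta})\rceil$ with $(1+\delta)H(\Lambda)<1$. For each $R$, almost surely, the first $n_{j-1}$ observations eventually avoid $B_{R\rho_{n_j}}$. The remaining blocks of observations are independent. By Stirling's formula on a finite partition, the $j$th block produces a measure in a given vague neighborhood of $\Lambda$ with probability at least
$$\exp\big(-(H(\Lambda)+o(1))a_{n_j}\big)=j^{-(1+\delta)H(\Lambda)+o(1)}.$$
These probabilities have infinite sum, and the second Borel–Cantelli lemma applies.

*Step 2: limit points of $\Phi_m$.* Apply Lemma B.1 with $n=2^j$ and $x=a_n$. Almost surely, for every sufficiently large $k_0$, its conclusions hold for all large $j$. By (c), $\mathbf V_m/\rho_m$ and $\mathbf W_m/\rho_m$ are bounded.

Take a subsequence along which $\Lambda_m\to\Lambda$ and $\rho_n/\rho_m\to t$, where $n\le m<2n$. The measure $\Lambda$ is absolutely continuous. For fixed $k$, the rescaled $\mu_k^m$ therefore converge to $\Lambda^{[t2^{k-1}]}$. Lemmas B.3 and B.1(b) show that, locally uniformly,
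$$\Phi_m\to\Phi:=\lim_{k\to\infty}\Phi_{\Lambda^{[t2^k]}} . \tag{B.3}$$
Limit points of $(0,\mathbf W_m/\rho_m)$ and of $(\mathbf V_m/\rho_m,0)$ belong to the graph of $\partial\Phi$.

*Step 3: upper bound.* Since $H(\Lambda)<\infty$, Jensen's inequality on $B_R\setminus B_{R_0}$, with $R\to\infty$ and then $R_0\to\infty$, gives
$$\big(\Lambda(B_R)-|B_R|\big)^2=o(R^d).$$
So the annulus contributes $o(1)$ to $H(\Lambda^{[R]})$, and $H(\Lambda^{[R]})\to H(\Lambda)\le1$. By (2.1) and (B.3), the graph of $\partial\Phi$ lies in $\{(y,u):|u-y|\le\kappa_d\}$. All limit points of $\mathbf V_m/\rho_m$ and $\mathbf W_m/\rho_m$ thus have norm at most $\kappa_d$.

*Step 4: lower bound.* Let $0<|v|<\kappa_d$. The ratio of the two sides of (2.1) is invariant under translations, rotations and dilations. Hence there is $\Lambda\in\mathcal M$ with $H(\Lambda)<1$ and $\partial\Phi_\Lambda(0)=\{v\}$.

By Step 1, $\Lambda$ is almost surely a limit point of $\Lambda_m$. Since $\Lambda^{[R]}=\Lambda$ for large $R$, (B.3) shows that $v$ is a limit point of $\mathbf W_m/\rho_m$.

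The subdifferential of the conjugate $\Phi_\Lambda^*$ has the transposed graph, and so has the same maximal displacement. We may therefore also choose $\Lambda$ with $\partial\Phi^*_\Lambda(0)=\{v\}$. This makes $v$ a limit point of $\mathbf V_m/\rho_m$.

Letting $v$ range over a countable dense set identifies both cluster sets. They are bounded by Step 2, so $\kappa_d<\infty$. Any $\Lambda\in\mathcal M$ with $0<H(\Lambda)<\infty$ shows that $\kappa_d>0$. ∎

### B.5 Proof of Theorem 2.3

Use Lemma B.1 with $x=1$ and $m=n$, so that $\rho=n^{-1/d}$ and $w_k=1/n$. The point process $\sum_{i\le n}\delta_{Z_i/\rho}$ converges in distribution to $\Pi$. By Lemma B.3, the rescaled potentials of finitely many $\mu_k^n$ converge jointly to the $\Phi_{\Pi^{[2^{k-1}]}}$. This holds on the event that the latter are defined, whose probability tends to one as $k\to\infty$.

Apply Lemma B.1(b), letting first $n$, then $k$, then $k_0$ tend to infinity. The sequence $\Phi_{\Pi^{[2^k]}}$ is Cauchy in probability for locally uniform convergence. Calling its limit $\Phi_\Pi$, we also get
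$$\rho^{-2}\phi_{P_n}(\rho\,\cdot)\Rightarrow\Phi_\Pi . \tag{B.4}$$

The law of $\Phi_\Pi$ is rotation invariant by construction. For $P=\mathrm U$, the proof of (B.4) applies with the same constants at the moving point $\rho z$, for any fixed $z$. Consequently, $\Phi_\Pi(z+\cdot)-\langle z,\cdot\rangle$ has the same law as $\Phi_\Pi$, modulo constants.

A convex function $\Phi$ is differentiable at almost every $z$, and $\Phi-\langle z,\cdot\rangle$ has at most one minimizer for almost every $z$. By the invariance just proved and Fubini's theorem, both properties hold for $\Phi_\Pi$ at $z=0$ almost surely.

Lemma B.1(c) gives tightness of $n^{1/d}(\mathbf V_n,\mathbf W_n)$. Together with (B.4), this shows that the minimizer $\xi$ exists and that the stated convergence holds.

We may select $\mathbf Q_n(0)$ among the observations. The distance from $0$ to the sample, multiplied by $n^{1/d}$, converges in law to a positive random variable. Hence $\xi\ne0$ almost surely.

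Finally, apply Lemma B.1(c) with a fixed $k_0$ and an arbitrary $x\ge1$. The norm of the limit exceeds $Cx^{1/d}$ with probability at most $e^{-x}$. ∎
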